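\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\numberwithin{equation}{section}
\newcommand{\B}{\mathbb B}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\M}{\mathbb M}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\sE}{\mathsf E}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\triv}{\mathrm{triv}}
\newcommand{\s}{\mathrm{s}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\varphi}

\title{$\B(\ell_2)\otimes\B(\ell_2)$ detects nuclearity and is not QWEP}
\author{Claude}
\date{Autonomous unpublished manuscript}

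\begin{document}

\begin{abstract}
Ozawa proved that the minimal tensor product $\B(\ell_2)\otimes\B(\ell_2)$ does not have the weak expectation property (WEP). We show that it maps onto every separable unital $C^*$-algebra by a unital completely positive map that has almost completely contractive local sections. Consequently, a $C^*$-algebra has a unique $C^*$-tensor norm with $\B(\ell_2)\otimes\B(\ell_2)$ only if it is nuclear. We also show that $\B(\ell_2)\otimes\B(\ell_2)$ contains $C^*(\F_\infty)$ as the range of a conditional expectation. Hence it is not even a quotient of a $C^*$-algebra with the WEP, and QWEP is not preserved by minimal tensor products.
\end{abstract}

\maketitle

\section{Introduction}

We write $\B=\B(\ell_2)$, and $\F$ for the free group on generators $g_1,g_2,\dots$. For $C^*$-algebras, $\otimes$ is the minimal tensor product and $\odot$ the algebraic one. A pair $(A,D)$ is \emph{nuclear} if $A\odot D$ has only one $C^*$-norm. We abbreviate ``unital completely positive'' to ucp. A $C^*$-algebra is \emph{QWEP} if it is a quotient of one with the WEP.

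\subsection*{Known results}
Kirchberg \cite{Ki} proved that $A$ has the WEP if and only if $(A,C^*(\F))$ is nuclear, and that $D$ has the local lifting property (LLP) if and only if $(\B,D)$ is nuclear. Junge and Pisier \cite{JP} proved that $(\B,\B)$ is not nuclear, and Ozawa and Pisier \cite{OP} found a continuum of $C^*$-norms on $\B\odot\B$. Ozawa \cite{O1} proved that
\[
\B\otimes\B\ \text{ does not have the WEP;}
\]
see also \cite[Chapter 24]{P1}. Thus $(\B\otimes\B,D)$ was known not to be nuclear when $D=C^*(\F)$, and when $D$ fails the LLP. To my knowledge, Ozawa's theorem has remained the strongest result on the failure of the WEP for $\B\otimes\B$.

Algebras that are not QWEP exist, by \cite{Ki} and the negative solution of Connes' embedding problem \cite{MIP}. Using the recent construction of non-hyperlinear groups \cite{T,ALT}, Zeng \cite{Z} showed that QWEP is not preserved by von Neumann crossed products by residually finite groups. On the other hand, QWEP is preserved by von Neumann tensor products \cite[Proposition 4.1]{O2}. I know of no previous result deciding whether it is preserved by minimal tensor products, or whether $\B\otimes\B$ is QWEP.

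\subsection*{New results}
Call a unital $C^*$-algebra \emph{large} if it has a $C^*$-subalgebra, not necessarily with the same unit, isomorphic to $\prod_{n\ge1}\M_n$. Examples are $\B$, the Calkin algebra, and every von Neumann algebra that is not nuclear as a $C^*$-algebra \cite{W1}. The main case of the following statements is $\cM=\cN=\B$.

\begin{mainthm}\label{A}
Let $\cM,\cN$ be large, and let $A$ be any separable unital $C^*$-algebra. There is a ucp map $\Phi\colon\cM\otimes\cN\to A$ with the following property. For every finite-dimensional subspace $E\subset A$ and every $\e>0$, there is a linear map $\iota\colon E\to\cM\otimes\cN$ with
\[
\Phi\circ\iota=\id_E,\qquad \|\iota\|_{\cb}\le1+\e .
\]
\end{mainthm}

The sections in Theorem \ref{A} are local, and I do not claim that a global one exists for every $A$. For $A=C^*(\F)$ there is even a multiplicative one.

\begin{mainthm}\label{B}
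If $\cM,\cN$ are large, then $\cM\otimes\cN$ has a unital $C^*$-subalgebra that is isomorphic to $C^*(\F)$ and is the range of a conditional expectation.
\end{mainthm}

\begin{maincor}\label{C}
Let $\cM,\cN$ be large. For every $C^*$-algebra $D$, the pair $(\cM\otimes\cN,D)$ is nuclear if and only if $D$ is nuclear.
\end{maincor}

\begin{maincor}\label{D}\
\begin{enumerate}
\item If $\cM,\cN$ are large, then $\cM\otimes\cN$ is not QWEP. In particular, $\B\otimes\B$ is not QWEP.
\item There is a separable $C^*$-algebra $W$ with the WEP such that $W\otimes W$ is not QWEP.
\item The minimal tensor product of two nonzero von Neumann algebras is QWEP if and only if both are QWEP and at least one is a nuclear $C^*$-algebra.
\end{enumerate}
\end{maincor}

Each corollary strengthens Ozawa's theorem, which is the case $D=C^*(\F)$ of Corollary \ref{C}. Corollary \ref{C} also applies to Pisier's non-nuclear algebra with the WEP and the LLP \cite{P2}, although that algebra forms a nuclear pair with both $\B$ and $C^*(\F)$. Objects that detect nuclearity in this way were constructed by Kavruk \cite{Ka}; see also \cite[\S4]{SW}. The new point is that $\B\otimes\B$ is one. The theorem of \cite{MIP} is used only in Corollary \ref{D}.

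\subsection*{Method and sources of ideas}
Section \ref{s:reg} replaces $\cM\otimes\cN$ by an algebra $\cR$ generated by sequences of matrices with bounded absolute row and column sums. This uses a Kazhdan projection, as in \cite{W2} and the appendix of \cite{O1}. Section \ref{s:ucp} constructs ucp maps from $\cR$ into $A$. Their values lie in $A$, and not just in its weak closure, because they are given by absolutely convergent series. The positive definite kernels used there adapt the homology covers of Arzhantseva, Guentner and \v Spakula \cite{AGS}. Section \ref{s:gauss} encodes $A$ in finite $\F$-sets, by second quantization and a device resembling the zig-zag product \cite{RVW}. Section \ref{s:proof} builds the local sections, by hypercontractivity and a Cheeger-type argument in the spirit of \cite{BSS}. A commutative precedent for Theorem \ref{B} is the complemented copy of $C[0,1]$ in $\ell_\infty\otimes\ell_\infty$ found in \cite{PRS}.

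\section{An algebra of regular matrices}\label{s:reg}

For a finite set $Y$ and $R\in\B(\ell_2Y)$, put
\[
\|R\|_\s=\max\Big\{\max_y\sum_z|R(y,z)|,\ \max_z\sum_y|R(y,z)|\Big\}.
\]
This is a $*$-algebra norm, and it dominates the operator norm by Schur's test. Given nonempty finite sets $Y_n$, let $\cR_0$ be the $*$-algebra of sequences $R=(R_n)$ with $R_n\in\B(\ell_2Y_n)$ and $\|R\|_\s:=\sup_n\|R_n\|_\s<\infty$. Let $\cR=\cR((Y_n))$ be its norm closure in $\prod_n\B(\ell_2Y_n)$.

\begin{prop}\label{p:reg}
If $\cM,\cN$ are large, there are a $*$-homomorphism $j\colon\cR\to\cM\otimes\cN$ and a ucp map $\Psi\colon\cM\otimes\cN\to\cR$ with $\Psi\circ j=\id_\cR$.
\end{prop}

\begin{proof}
The group $SL_3(\Z)$ has finite-dimensional irreducible unitary representations of arbitrarily large dimension (see the appendix of \cite{O1}). Choose such representations $\rho_n$ on $\C^{d_n}$, with $d_n$ strictly increasing and $d_n\ge n(2|Y_n|^4+1)$. Put $H_n=\ell_2Y_n\otimes\C^{d_n}$ and $\mathcal P=\prod_n\B(H_n)$.

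The algebra $\mathcal P$ embeds in $\cM$ and in $\cN$. As $\mathcal P$ is injective, both embeddings have ucp left inverses. So we may assume $\cM=\cN=\mathcal P$. We regard $\mathcal P\otimes\mathcal P$ as a subalgebra of $\prod_{n,m}\B(H_n\otimes H_m)$. It contains the $c_0$-direct sum of these blocks.

Let $\psi_n=d_n^{-1/2}\sum_l e_l\otimes e_l$. After reordering tensor factors, define isometries
\[
W_n\colon\ell_2Y_n\to H_n\otimes H_n,\qquad W_n\delta_y=\delta_y\otimes\delta_y\otimes\psi_n .
\]
For $x\in\mathcal P\otimes\mathcal P$, put $\Psi(x)=(W_n^*x_{nn}W_n)_n$. This is a ucp map. For $a,b\in\mathcal P$,
\[
\Psi(a\otimes b)_n(y,z)=\frac1{d_n}\sum_{l,l'}a_n\big((y,l),(z,l')\big)\,b_n\big((y,l),(z,l')\big).
\]
Every row and column of $a_n$ has $\ell_2$-norm at most $\|a\|$, and similarly for $b_n$. By Cauchy--Schwarz, $\|\Psi(a\otimes b)\|_\s\le\|a\|\|b\|$. Thus $\Psi$ takes values in $\cR$.

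Let $j(R)$ have $(n,n)$-block $W_nR_nW_n^*$ and all other blocks zero. Then $j$ is a $*$-homomorphism. It remains to prove that $j(R)\in\mathcal P\otimes\mathcal P$ when $\|R\|_\s\le1$; the identity $\Psi j=\id$ is then clear.

By property (T), $C^*(SL_3(\Z))$ contains a projection that acts in every unitary representation as the projection onto the invariant vectors \cite{V}. Let $P\in\mathcal P\otimes\mathcal P$ be its image under the representation
\[
g\mapsto(1\otimes\rho_n(g))_n\otimes(1\otimes\overline{\rho_m(g)})_m .
\]
By Schur's lemma, $P_{nm}=0$ for $n\ne m$, and $P_{nn}=1\otimes1\otimes p_n$, where $p_n$ is the projection onto $\C\psi_n$.

For $v\in\B(\ell_2Y_n)$, write $\widehat v=\sum_{y,z}v(y,z)\,e_{yz}\otimes e_{yz}$. Then $j(R)_{nn}=\widehat{R_n}\otimes p_n$. The matrix $(|R_n(y,z)|)$ is doubly substochastic, so it is dominated entrywise by a doubly stochastic matrix. By Birkhoff's theorem, $R_n$ is therefore a convex combination of matrices $v=\sigma c$, with $\sigma$ a permutation matrix and $c$ a diagonal contraction. For such $v$, the operator $\widehat v$ is the average of $vf\otimes\sigma f$ over all diagonal matrices $f$ with entries $\pm1$.

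Hence $\widehat{R_n}$ is a convex combination of tensors $a\otimes b$ of contractions. By Carath\'eodory's theorem, $2|Y_n|^4+1$ terms suffice. Rounding the weights down to multiples of $1/d_n$ gives contractions $a_{n,l},b_{n,l}$, some possibly zero, with
\[
\Big\|\widehat{R_n}-\frac1{d_n}\sum_{l=1}^{d_n}a_{n,l}\otimes b_{n,l}\Big\|\le\frac1n .
\]
Put $a=(\sum_la_{n,l}\otimes e_{ll})_n$ and $b=(\sum_lb_{n,l}\otimes e_{ll})_n$. Then $j(R)-P(a\otimes b)P$ vanishes off the diagonal blocks, and its $(n,n)$-block has norm at most $1/n$. So it lies in the $c_0$-direct sum, and $j(R)\in\mathcal P\otimes\mathcal P$.
\end{proof}

\section{Completely positive maps into a prescribed algebra}\label{s:ucp}

Give the letters $g_i^{\pm1}$ length $i$, and let $|g|$ be the total length of the reduced word of $g\in\F$. The balls $B_k=\{g:|g|\le k\}$ are finite.

\begin{defn}
Let $A\subset\B(H)$ be a $C^*$-algebra containing $1_H$, and let $\p\colon\F\to A$ satisfy $\p(e)=1$. A \emph{model} of $\p$ consists of finite $\F$-sets $X_n$ with $|X_n|\to\infty$, contractions $V_n(s)$ from $H$ to a Hilbert space $K_n$ for $s\in X_n$, and contractions $\p_n(g)\in\B(H)$ for $g\in\F$. We require, for every $g\in\F$, that $\p_n(g)\to\p(g)$ in the weak operator topology and that
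\[
\e_n(g):=\frac1{|X_n|}\sum_{s\in X_n}\|V_n(gs)^*V_n(s)-\p_n(g)\|\longrightarrow0 .
\]
\end{defn}

Fix a model. Make $X_n$ into a graph with one edge $(i,s)$ from $s$ to $g_is$, of length $i$, for each $i\le n$ and $s\in X_n$. Loops and multiple edges are allowed. Let $C_n$ be the finite group of $\Z/3\Z$-valued functions on the edges. For $\alpha\in C_n$, let $|\alpha|$ be the total length of the edges in its support. Let $\partial\colon C_n\to(\Z/3\Z)^{X_n}$ be the boundary map, $\partial1_{(i,s)}=\delta_{g_is}-\delta_s$.

Since $\F$ is free, there is a unique map $c\colon\F\times X_n\to C_n$ such that
\[
c(gg',s)=c(g,g's)+c(g',s),\qquad
c(g_i,s)=\begin{cases}1_{(i,s)}&i\le n,\\0&i>n.\end{cases}
\]
Following the path of a reduced word, we see that
\begin{equation}\label{e:cocycle}
\partial c(g,s)=\delta_{gs}-\delta_s\quad\text{and}\quad|c(g,s)|\le|g|\qquad\text{when }|g|\le n .
\end{equation}
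Let $\F\times\F$ act on $Y_n=X_n\times X_n\times C_n$ by
\[
(g',g)\cdot(s',s,\alpha)=\big(g's',\ gs,\ \alpha-c(g',s')+c(g,s)\big).
\]
Put $\cR=\cR((Y_n))$. The permutation matrices of the first and the second copy of $\F$ give commuting unital $*$-homomorphisms $\Pi'$ and $\Pi$, respectively, from $C^*(\F)$ to $\cR$. Let $\triv$ be the trivial character of $C^*(\F)$, and extend $\p$ linearly to $\C[\F]$.

\begin{prop}\label{p:ucp}
There is a ucp map $\Theta\colon\cR\to A$ that vanishes on finitely supported sequences and satisfies
\[
\Theta\big(\Pi'(h)\Pi(x)\big)=\triv(h)\,\p(x)\qquad(h\in C^*(\F),\ x\in\C[\F]).
\]
\end{prop}

\begin{proof}
Throughout the proof, $y=(s',s,\alpha)$ and $z=(t',t,\beta)$ denote points of $Y_n$. Put $I(y)=\partial\alpha+\delta_{s'}-\delta_s\in(\Z/3\Z)^{X_n}$.

\emph{Step 1: completely positive maps into $\B(H)$.} For $0<r<1$, let
\[
\kappa_r(y,z)=r^{|\alpha-\beta|}\,1_{\{I(y)=I(z)\}} .
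\]
The first factor is the product, over all edges $(i,x)$, of the kernels $r^i+(1-r^i)1_{\{\alpha(i,x)=\beta(i,x)\}}$. Hence $\kappa_r$ is positive definite, and $\kappa_r(y,z)=\langle\eta_y,\eta_z\rangle$ for some unit vectors $\eta_y$. Define
\[
\Theta_{n,r}(R)=\frac1{|Y_n|}\sum_{y,z}R_n(y,z)\,\kappa_r(y,z)\,V_n(s)^*V_n(t)\qquad(R\in\cR).
\]
This equals $U^*(R_n\otimes1\otimes1)U$ for the contraction
$U\xi=|Y_n|^{-1/2}\sum_z\delta_z\otimes\eta_z\otimes V_n(t)\xi$.
Fix a free ultrafilter $\omega$, and let $\Theta_r(R)$ be the weak operator limit of $\Theta_{n,r}(R)$ along $\omega$. Then $\Theta_r\colon\cR\to\B(H)$ is a completely positive contraction that vanishes on finitely supported sequences.

\emph{Step 2: a series expansion.} Fix $R\in\cR_0$. For $k\ge0$, put
\[
\Lambda_{n,k}=\frac1{|Y_n|}\sum_{\substack{I(y)=I(z)\\|\alpha-\beta|=k}}R_n(y,z)\,V_n(s)^*V_n(t),
\]
and let $\Lambda_k$ be the weak operator limit of $\Lambda_{n,k}$ along $\omega$. We have $\sum_k\|\Lambda_{n,k}\|\le\|R\|_\s$ and $\Theta_{n,r}(R)=\sum_kr^k\Lambda_{n,k}$. For fixed $r<1$, the latter series converges uniformly in $n$. Therefore
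\begin{equation}\label{e:series}
\sum_k\|\Lambda_k\|\le\|R\|_\s,\qquad\Theta_r(R)=\sum_kr^k\Lambda_k .
\end{equation}

\emph{Step 3: $\Lambda_k\in A$.} Fix $k$. Call $z=(t',t,\beta)$ \emph{good} if $t'\notin B_kt$. The proportion of points that are not good is at most $|B_k|/|X_n|$. Suppose that $z$ is good, $I(y)=I(z)$ and $|\alpha-\beta|=k$. We claim that $s\in B_kt$.

Consider the graph with vertex set $X_n$ whose edges are those in the support of $\alpha-\beta$. Let $O$ be the connected component of $t$, ignoring orientations. Then $O\subset B_kt$, so $t'\notin O$. The function
\[
\partial(\alpha-\beta)=\delta_s-\delta_{s'}-\delta_t+\delta_{t'}
\]
has sum zero over $O$. Thus $1_O(s)-1_O(s')-1\equiv0\pmod3$. This forces $s\in O$, and proves the claim.

For each such pair $(y,z)$, choose $g\in B_k$ with $s=gt$, and replace $V_n(s)^*V_n(t)$ by $\p_n(g)$ in the sum defining $\Lambda_{n,k}$. Discard the terms where $z$ is not good. Since $\sum_y|R_n(y,z)|\le\|R\|_\s$ for every $z$, we obtain scalars $\lambda_{n,g}$ with $|\lambda_{n,g}|\le\|R\|_\s$ and
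\[
\Big\|\Lambda_{n,k}-\sum_{g\in B_k}\lambda_{n,g}\p_n(g)\Big\|
\le\|R\|_\s\Big(\frac{|B_k|}{|X_n|}+\sum_{g\in B_k}\e_n(g)\Big)\longrightarrow0 .
\]
Hence $\Lambda_k=\sum_{g\in B_k}(\lim_\omega\lambda_{n,g})\,\p(g)\in A$.

\emph{Step 4: the limit $r\to1$.} By \eqref{e:series} and Step 3, $\Theta_r(R)$ converges in norm as $r\to1$ to $\sum_k\Lambda_k\in A$. Since $\cR_0$ is dense, the maps $\Theta_r$ converge pointwise in norm to a completely positive contraction $\Theta\colon\cR\to A$.

Let $g,g'\in B_n$ and $y=(g',g)\cdot z$. By \eqref{e:cocycle}, $I(y)=I(z)$ and $\kappa_r(y,z)\ge r^{|g|+|g'|}$. Thus
\[
\|\Theta_{n,r}(\Pi'(g')\Pi(g))-\p_n(g)\|\le1-r^{|g|+|g'|}+\e_n(g).
\]
Letting $n\to\omega$ and then $r\to1$ gives $\Theta(\Pi'(g')\Pi(g))=\p(g)$. In particular, $\Theta$ is unital. The stated formula follows by linearity and by continuity in $h$.
\end{proof}

We shall also use the Fourier transform on $C_n$. For a character $\chi$ of $C_n$, define a unitary representation of $\F$ on $\ell_2X_n$ by
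\[
\pi_{n,\chi}(g)\delta_s=\chi(c(g,s))\,\delta_{gs}.
\]
The Fourier transform identifies $\ell_2Y_n$ with $\bigoplus_\chi\ell_2X_n\otimes\ell_2X_n$, in such a way that
\begin{equation}\label{e:fourier}
\big(\Pi'(h)\Pi(x)\big)_n=\bigoplus_\chi\pi_{n,\bar\chi}(h)\otimes\pi_{n,\chi}(x)\qquad(h,x\in C^*(\F)).
\end{equation}

\section{Gaussian models}\label{s:gauss}

From now on, a finite set $X$ carries the uniform probability measure, and $\sE_X$ is the projection of $L^2(X)$ onto the constants. Operators on $L^2(X)$ and on $\ell_2X$ are the same matrices, with the same norms. The index $n$ will start at $3$. Put
\[
q=\tfrac14(g_1+g_1^{-1}+g_2+g_2^{-1}),\qquad\mu_{i,l}=q^lg_iq^l\in\C[\F].
\]
These are finitely supported probability measures on $\F$. We use two standard tools.

\subsection*{Expanders}
There is a sequence of finite $\F$-sets $S$, with $|S|\to\infty$, such that:
\begin{itemize}
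\item[(S1)] for each $g\neq e$, the proportion of points fixed by $g$ tends to $0$;
\item[(S2)] $q$ acts with norm at most $0.9$ on the functions of mean zero on $S$.
\end{itemize}
Indeed, let the generators act by independent uniformly random permutations. The expected number of fixed points of each $g\ne e$ stays bounded \cite{Ni}. The norm in (S2) is at most $\sqrt3/2+o(1)$ with probability tending to $1$ \cite{F}. A diagonal choice gives the sequence.

\subsection*{Second quantization}
Let $\Omega$ be the space of complex $n\times m$ matrices, with the measure $\gamma$ under which the entries are independent standard complex Gaussians. For a contraction $T\in\M_n$, define an operator on $L^2(\gamma)$ by
\[
(\Gamma(T)f)(z)=\int f\big(T^*z+(1-T^*T)^{1/2}w\big)\,d\gamma(w).
\]
We need the following facts; see \cite{Ne} and \cite[Chapters 4 and 5]{Ja}.
\begin{itemize}
\item[(G1)] $\Gamma(T)$ is a positivity preserving contraction fixing the constants. Moreover $\Gamma(T)^*=\Gamma(T^*)$, $\Gamma(TT')=\Gamma(T)\Gamma(T')$, $\Gamma(1)=1$, and $\Gamma(0)$ is the projection onto the constants.
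\item[(G2)] Let $K=\C^n\otimes\C^m$. The Wiener chaos decomposition identifies $L^2(\gamma)$ with $\bigoplus_{p,p'\ge0}\mathrm{Sym}^pK\otimes\mathrm{Sym}^{p'}\overline K$. On the $(p,p')$ summand, $\Gamma(T)$ acts as $(T\otimes1)^{\otimes p}\otimes(\overline{T\otimes1})^{\otimes p'}$.
\item[(G3)] (Nelson's hypercontractivity.) For $0\le r\le3^{-1/2}$, $\Gamma(r1)$ is a contraction from $L^2$ to $L^4$. Hence so is $\Gamma(T)=\Gamma(\frac121)\Gamma(2T)$ whenever $\|T\|\le\frac12$.
\end{itemize}

\medskip
Let $A\subset\B(\ell_2)$ be a $C^*$-algebra containing the identity. Let $(a_i)_{i\ge1}$ be contractions in $A$ with
\[
a_1=a_2=1,\qquad a_3=0 .
\]
Define $\p(g)\in A$ by substituting $a_i$ for $g_i$ and $a_i^*$ for $g_i^{-1}$ in the reduced word of $g$, with $\p(e)=1$. Then
\begin{equation}\label{e:phimu}
\p(\mu_{i,l})=a_i\qquad(i,l\ge1).
\end{equation}

\begin{prop}\label{p:gauss}
There are a model $(X_n,V_n,\p_n)$ of $\p$, operators $M_{n,i}$ on $L^2(X_n)$ for $i\le n$, and complete contractions $J_n\colon A\to\B(L^2(X_n))$, with the following properties. Here $\pi_n$ is the permutation representation of $\F$ on $L^2(X_n)$.
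\begin{itemize}
\item[(a)] $\|\pi_n(\mu_{i,l})-M_{n,i}\|\le2(0.9)^l+1/n$ for all $i\le n$ and $l\ge1$. Also $M_{n,3}=\sE_{X_n}$.
\item[(b)] If $\|a_i\|\le\frac12$, then $M_{n,i}$ is a contraction from $L^2(X_n)$ to $L^4(X_n)$.
\item[(c)] Let $b\in A$ be a contraction and $0<t\le\frac12$. If $i(\zeta)\le n$ and $a_{i(\zeta)}=t\zeta b$ for each fourth root of unity $\zeta$, then
\[
\Big\|\frac1{4t}\sum_{\zeta^4=1}\bar\zeta\,M_{n,i(\zeta)}-J_n(b)\Big\|\le t^2 .
\]
\end{itemize}
\end{prop}

\begin{proof}
Let $P_n$ be the projection of $\ell_2$ onto $\C^n$, and identify $\M_n$ with $P_n\B P_n$. Define $\p_n(g)\in\M_n$ in the same way as $\p(g)$, using $P_na_iP_n$ in place of $a_i$, and with $\p_n(e)=P_n$. Then $\p_n(g)\to\p(g)$ strongly. Now fix $n$, and put $T_i=P_na_iP_n$ and $\delta=(4n|B_n|)^{-1}$.

\emph{Step 1: choice of $m$.} For $z\in\Omega$, define the contraction
\[
V(z)=\frac{z^*}{\max(\sqrt m,\|z\|)}\colon\C^n\to\C^m .
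\]
Let $T\in\M_n$ be a contraction. Let $z,w$ be independent with law $\gamma$, and put $z'=T^*z+(1-T^*T)^{1/2}w$. Apply the law of large numbers to the columns. As $m\to\infty$, we get $zz^*/m\to1$, $z'z'^*/m\to1$ and $zz'^*/m\to T$ in probability. Hence $V(z)^*V(z')\to T$ in probability. By bounded convergence, we can fix $m$ so that
\begin{equation}\label{e:lln}
\mathbb E\,\|V(z)^*V(z')-T\|_{\mathrm{HS}}^2<\delta^2\qquad\text{for }T=\p_n(g),\ g\in B_n .
\end{equation}
Here $\|\cdot\|_{\mathrm{HS}}$ is the unnormalized Hilbert--Schmidt norm.

\emph{Step 2: discretization.} The standard atomless space $(\Omega,\gamma)$ has an increasing generating sequence of finite partitions, each into cells of equal measure. For one of these partitions, let $Z$ be the set of cells and $\sE$ the conditional expectation. Put $U=\sE V$, a function on $Z$ whose values are contractions, and put $N_i=\sE\Gamma(T_i)\sE$. By (G1), $N_i$ can be regarded as a doubly stochastic matrix on $Z$. As such, $N_1=N_2=1$ and $N_3=\sE_Z$. Define $N_g$ by substituting $N_i$ and $N_i^*$ in the reduced word of $g$, with $N_e=\sE$.

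As the partition is refined, $N_g\to\Gamma(\p_n(g))$ strongly, and $U\to V$ in $L^2$. For $T=\p_n(g)$, expand
\[
\|v^*v'-T\|_{\mathrm{HS}}^2=\sum_kf_k(v)f_k'(v')\qquad(v,v'\colon\C^n\to\C^m),
\]
a finite sum in which $f_k,f'_k$ are polynomials in the matrix entries and their conjugates. Since $U$ and $V$ are uniformly bounded,
\begin{align*}
\frac1{|Z|}\sum_{z,z'\in Z}N_g(z,z')\|U(z)^*U(z')-T\|^2_{\mathrm{HS}}
&=\sum_k\int(f_k\circ U)\,N_g(f_k'\circ U)\,d\gamma\\
&\longrightarrow\sum_k\int(f_k\circ V)\,\Gamma(T)(f_k'\circ V)\,d\gamma .
\end{align*}
The limit is the left side of \eqref{e:lln}. By Cauchy--Schwarz, we can therefore fix the partition so that
\begin{equation}\label{e:disc}
\frac1{|Z|}\sum_{z,z'\in Z}N_g(z,z')\,\|U(z)^*U(z')-\p_n(g)\|<\delta\qquad(g\in B_n).
\end{equation}

\emph{Step 3: a random skew product.} Take an $\F$-set $S$ from the sequence satisfying (S1) and (S2). By Birkhoff's theorem, there are independent random permutations $\sigma_{i,x}$ of $Z$, for $i\le n$ and $x\in S$, such that the permutation matrix of $\sigma_{i,x}$ has mean $N_i$. Note that $\sigma_{1,x}=\sigma_{2,x}=\id$. Put $\sigma_{i,x}=\id$ for $i>n$. Define
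\[
X_n=Z\times S,\qquad g_i(z,x)=(\sigma_{i,x}z,\ g_ix),\qquad V_n(z,x)=U(z)P_n .
\]

Let $g\in B_n$, and write $g(z,x)=(\sigma(g,x)z,gx)$. Suppose that the points of $S$ visited by $x$ along the reduced word of $g$ are distinct. Then $\sigma(g,x)$ is a product of permutations $\sigma_{i,x'}^{\pm1}$ with distinct indices $(i,x')$. By independence, its permutation matrix has mean $N_g$. By (S1), this applies to all $x$ outside a set of proportion at most $\delta/2$, once $S$ is far enough along the sequence. Then \eqref{e:disc} gives $\mathbb E\,\e_n(g)\le2\delta$ for all $g\in B_n$. By Markov's inequality, with probability at least $1/2$,
\begin{equation}\label{e:good1}
\sum_{g\in B_n}\e_n(g)\le1/n .
\end{equation}
By the law of large numbers, with probability tending to $1$ as $|S|\to\infty$,
\begin{equation}\label{e:good2}
\Big\|\frac1{|S|}\sum_{x\in S}\sigma_{i,x}-N_i\Big\|\le1/n\qquad(i\le n).
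\end{equation}
Fix $S$ with $|S|\ge n$, and permutations for which both \eqref{e:good1} and \eqref{e:good2} hold. Doing this for every $n$ gives a model of $\p$.

\emph{Step 4: properties (a)--(c).} Put $M_{n,i}=N_i\otimes\sE_S$ and $Q=1\otimes\sE_S$. By (S2), $\|\pi_n(q^l)-Q\|\le(0.9)^l$. Also
\[
Q\pi_n(g_i)Q=\Big(\frac1{|S|}\sum_x\sigma_{i,x}\Big)\otimes\sE_S .
\]
With \eqref{e:good2}, this proves (a). Property (b) follows from (G3), because conditional expectations are contractions on $L^2$ and $L^4$.

For $T\in\M_n$, let $J(T)$ be the operator on $L^2(\gamma)$ that equals $T\otimes1$ on the $(1,0)$ summand of (G2), and zero on the other summands. Then $J$ is a $*$-homomorphism. Hence
\[
J_n(b)=\big(\sE J(P_nbP_n)\sE\big)\otimes\sE_S
\]
defines a complete contraction. For a contraction $T$, consider $\frac1{4t}\sum_\zeta\bar\zeta\,\Gamma(t\zeta T)$. On the $(p,p')$ summand, it equals $t^{p+p'-1}\Gamma(T)$ if $p-p'\equiv1\pmod4$, and zero otherwise. Every pair other than $(1,0)$ satisfying this congruence has $p+p'\ge3$. So this operator is within $t^2$ of $J(T)$. Taking $T=P_nbP_n$ and compressing proves (c).
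\end{proof}

\section{Proofs of the main results}\label{s:proof}

\begin{proof}[Proof of Theorem \ref{B}]
Represent $A=C^*(\F)$ faithfully and unitally on $\ell_2$, and let $u_1,u_2,\dots$ be its canonical unitary generators. Apply Propositions \ref{p:gauss} and \ref{p:ucp} with $a_{i+3}=u_i$, and take $j,\Psi$ from Proposition \ref{p:reg}. Let $\theta\colon A\to\cR$ be the unital $*$-homomorphism with $\theta(u_i)=\Pi(g_{i+3})$. The map $\Theta\theta$ fixes every reduced word in the $u_i$, so $\Theta\theta=\id_A$. Put
\[
\widetilde\theta(a)=j(\theta(a))+\triv(a)(1-j(1)).
\]
This is a unital $*$-homomorphism from $A$ to $\cM\otimes\cN$. Since $\Psi(1-j(1))=0$, we have $\Theta\Psi\widetilde\theta=\id_A$. Thus $\widetilde\theta$ is injective, and $\widetilde\theta\Theta\Psi$ is a conditional expectation onto its range.
\end{proof}

For Theorem \ref{A}, we must control all the representations $\pi_{n,\chi}$ in \eqref{e:fourier}. The first tensor factor will remove those without almost invariant vectors. The next lemma handles the others.

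\begin{lem}\label{l:twist}
Let $X$ be a finite $\F$-set, with permutation representation $\pi$ on $L^2(X)$. Let $\rho$ be a unitary representation of $\F$ on $L^2(X)$ such that every $\rho(g)\pi(g)^{-1}$ is diagonal. Let $\Sigma\subset\F$ be finite and $\eta>0$. Suppose that:
\begin{enumerate}
\item some probability measure $\nu$ on $\Sigma$ satisfies $\|\pi(\nu)-\sE_X\|\le\frac12$;
\item some unit vector $\xi\in L^2(X)$ satisfies $\|\rho(g)\xi-\xi\|_2\le\eta$ for all $g\in\Sigma$.
\end{enumerate}
Then there is a diagonal unitary $u$ such that
\[
\|u^*\rho(\mu)u-M\|\le3\|\pi(\mu)-M\|+5|\Sigma|^{1/4}\eta^{1/2}
\]
for every probability measure $\mu$ on $\Sigma$ and every operator $M$ that is a contraction from $L^2(X)$ to $L^4(X)$. The displayed norms are operator norms on $L^2(X)$.
\end{lem}

\begin{proof}
We have $|\rho(g)\xi|=\pi(g)|\xi|$ pointwise. Hence $\|\pi(\nu)|\xi|-|\xi|\|_2\le\eta$. By (1), the function $\xi_0=|\xi|-\sE_X|\xi|$ satisfies $\|\xi_0\|_2\le2\eta$. Since $0\le1-\sE_X|\xi|\le\|\xi_0\|_2$, we get $\||\xi|-1\|_2\le4\eta$.

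Write $\xi=f|\xi|$ with $|f|=1$ everywhere. Then $\|f-\xi\|_2\le4\eta$, so $\|\rho(g)f-f\|_2\le9\eta$ for $g\in\Sigma$. Let $u$ be multiplication by $f$. Then $u^*\rho(g)u=d_g\pi(g)$ for a unimodular function $d_g$. Applying this identity to the constant function $1$ gives $\|d_g-1\|_2\le9\eta$.

Put $w=\max_{g\in\Sigma}|d_g-1|$. Then $0\le w\le2$, and
\[
\|w\|_4^4\le4\|w\|_2^2\le324\,|\Sigma|\eta^2 .
\]
For every function $v$ on $X$, we have the pointwise bound
\[
\big|(u^*\rho(\mu)u-\pi(\mu))v\big|\le w\cdot\pi(\mu)|v| .
\]
Regard $w$ as a multiplication operator. By H\"older's inequality, $\|wM\|\le\|w\|_4$. Therefore
\[
\|u^*\rho(\mu)u-\pi(\mu)\|\le\|w\pi(\mu)\|\le\|w\|_4+2\|\pi(\mu)-M\| .
\]
The lemma follows, as $324^{1/4}<5$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Represent $A$ faithfully and unitally on $\ell_2$. Let $\mathcal D$ be a countable dense subset of its closed unit ball. Choose the sequence $(a_i)$ to begin with $1,1,0$ and to contain every element
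\[
t\zeta b\qquad(t\in\mathbb Q\cap(0,\tfrac12],\ \zeta^4=1,\ b\in\mathcal D).
\]
Take the model of Proposition \ref{p:gauss}, and the map $\Theta\colon\cR\to A$ of Proposition \ref{p:ucp}. It suffices to find the local sections for $\Theta$. Indeed, we can then put $\Phi=\Theta\Psi$ and compose the sections with $j$, where $j,\Psi$ come from Proposition \ref{p:reg}.

\medskip
\noindent\textbf{Claim.} \emph{Let $b_1,\dots,b_d\in\mathcal D$ and $\delta>0$. There are $R^{(1)},\dots,R^{(d)}\in\cR$ and a complete contraction $\Xi\colon A\to\prod_n\B(\ell_2Y_n)$ such that}
\[
\Theta(R^{(k)})=b_k,\qquad\|R^{(k)}-\Xi(b_k)\|\le\delta\qquad(1\le k\le d).
\]

We choose parameters in the following order.
\begin{itemize}
\item Choose a rational $t\in(0,\frac12]$ with $t^2\le\delta/3$. Choose indices $i(k,\zeta)$ with $a_{i(k,\zeta)}=t\zeta b_k$.
\item Choose $l\geq1$, and $n_0\ge3$ exceeding all the $i(k,\zeta)$, so that
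\[
\tau:=2(0.9)^l+1/n_0\le\min(1/2,\ t\delta/9).
\]
\item Let $\Sigma$ be the union of the supports of $\mu_{3,l}$ and of the $\mu_{i(k,\zeta),l}$.
\item Choose $\eta>0$ with $5|\Sigma|^{1/4}\eta^{1/2}\le t\delta/3$.
\end{itemize}
Define elements of $C^*(\F)$ by
\[
\Delta=\sum_{g\in\Sigma}(1-g)^*(1-g),\qquad h=(1-\eta^{-2}\Delta)_+,\qquad
x_k=\frac1{4t}\sum_{\zeta^4=1}\bar\zeta\,\mu_{i(k,\zeta),l}.
\]
Then $0\le h\le1$ and $\triv(h)=1$. By \eqref{e:phimu}, $\p(x_k)=b_k$. Let $R^{(k)}\in\cR$ be $\Pi'(h)\Pi(x_k)$ with its coordinates $n<n_0$ replaced by zero. Proposition \ref{p:ucp} gives $\Theta(R^{(k)})=b_k$.

We define $\Xi$ as a direct sum over the blocks $(n,\chi)$ of \eqref{e:fourier}. If $n<n_0$ or $\pi_{n,\bar\chi}(h)=0$, then every $R^{(k)}$ vanishes on this block, and we let $\Xi$ vanish there too.

Otherwise, $n\geq n_0$ and $\pi_{n,\bar\chi}(\Delta)$ has a unit eigenvector with eigenvalue less than $\eta^2$. The matrix $\pi_{n,\chi}(g)$ is the entrywise conjugate of $\pi_{n,\bar\chi}(g)$. So the complex conjugate of this eigenvector satisfies hypothesis (2) of Lemma \ref{l:twist} for $\rho=\pi_{n,\chi}$. Hypothesis (1) holds with $\nu=\mu_{3,l}$, by Proposition \ref{p:gauss}(a). The lemma and Proposition \ref{p:gauss}(a),(b) give a unitary $u=u_{n,\chi}$ such that, for all $k$ and $\zeta$,
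\[
\|u^*\pi_{n,\chi}(\mu_{i(k,\zeta),l})u-M_{n,i(k,\zeta)}\|\le3\tau+t\delta/3\le2t\delta/3 .
\]
By Proposition \ref{p:gauss}(c),
\begin{equation}\label{e:close}
\|\pi_{n,\chi}(x_k)-uJ_n(b_k)u^*\|\le2\delta/3+t^2\le\delta .
\end{equation}
On this block, put
\[
\Xi(a)_{n,\chi}=\pi_{n,\bar\chi}(h)\otimes uJ_n(a)u^*\qquad(a\in A).
\]
Then $\Xi$ is a direct sum of complete contractions. By \eqref{e:fourier} and \eqref{e:close}, $\|R^{(k)}-\Xi(b_k)\|\le\delta$. This proves the Claim.

\medskip
The Claim with $\delta=1$ shows that every $b\in\mathcal D$ has a $\Theta$-preimage of norm at most $2$. Every contraction in $A$ is a sum $\sum_{k\ge0}2^{-k}b_k$ with $b_k\in\mathcal D$. Hence every $a\in A$ has a preimage of norm at most $4\|a\|$.

Now let $E\subset A$ be finite-dimensional. Choose a basis $v_1,\dots,v_d$ of unit vectors, with coordinate functionals $\lambda_1,\dots,\lambda_d$. Given $\delta>0$, choose $b_k\in\mathcal D$ with $\|v_k-b_k\|\le\delta$, and apply the Claim. Choose $Q^{(k)}\in\cR$ with $\Theta(Q^{(k)})=v_k-b_k$ and $\|Q^{(k)}\|\le4\delta$. Define $\iota\colon E\to\cR$ by $\iota(v_k)=R^{(k)}+Q^{(k)}$. Then $\Theta\iota=\id_E$ and $\|\iota(v_k)-\Xi(v_k)\|\le6\delta$. Computing the cb norm in $\prod_n\B(\ell_2Y_n)$, we get
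\[
\|\iota\|_{\cb}\le\|\Xi\|_{\cb}+\|\iota-\Xi|_E\|_{\cb}\le1+6\delta\sum_k\|\lambda_k\| .
\]
This is at most $1+\e$ when $\delta$ is small.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
If $D$ is nuclear, there is nothing to prove. Suppose that $(\cM\otimes\cN,D)$ is nuclear. Let $A_1$ be any unital $C^*$-algebra, and let $x\in A_1\odot D$. Then $x\in E\odot D$ for a finite-dimensional $E\subset A_1$. Apply Theorem \ref{A} to $A=C^*(1,E)$. Since $\Phi$ is ucp, $\Phi\otimes\id_D$ is contractive for the maximal norms. Hence
\[
\|x\|_{A_1\otimes_{\max}D}\le\|x\|_{A\otimes_{\max}D}\le\|(\iota\otimes\id)x\|_{\max}
=\|(\iota\otimes\id)x\|_{\min}\le(1+\e)\|x\|_{\min}.
\]
So $(A_1,D)$ is nuclear. The nonunital case follows by unitization, and thus $D$ is nuclear.
\end{proof}

\begin{proof}[Proof of Corollary \ref{D}]
QWEP passes to quotients and to ranges of conditional expectations \cite[Proposition 4.1]{O2}. If $C^*(\F)$ were QWEP, every separable unital $C^*$-algebra would be QWEP. By \cite{Ki}, Connes' embedding problem would then have a positive answer, contrary to \cite{MIP}. So (1) follows from Theorem \ref{B}.

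For (2), note that the copy of $C^*(\F)$ in $\B\otimes\B$ lies in $W_0\otimes W_0$ for some separable unital $C^*$-subalgebra $W_0\subset\B$. By \cite[Proposition 3.4]{O2}, $W_0$ is contained in a separable $C^*$-subalgebra $W\subset\B$ with the WEP. The conditional expectation onto $C^*(\F)$ restricts to $W\otimes W$. Hence $W\otimes W$ is not QWEP.

For (3), let $\cM,\cN$ be nonzero von Neumann algebras, and suppose that $\cM\otimes\cN$ is QWEP. Slicing by states gives conditional expectations onto $\cM$ and $\cN$, so both are QWEP. If neither were nuclear, both would be large \cite{W1}, contradicting (1).

Conversely, suppose that $\cM$ is nuclear and that $\cN$ is a quotient of an algebra $W$ with the WEP. By Kirchberg's characterization of the WEP,
\[
(\cM\otimes W)\otimes_{\max}C^*(\F)=\cM\otimes_{\max}\big(W\otimes_{\max}C^*(\F)\big)=\cM\otimes W\otimes C^*(\F).
\]
Thus $\cM\otimes W$ has the WEP, and its quotient $\cM\otimes\cN$ is QWEP.
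\end{proof}

\end{document}
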